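# Lie's third theorem for higher Lie algebroids and the integration of Courant algebroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every Lie ∞-algebroid of finite type, over any base, is the Lie algebroid of a finite-dimensional Lie ∞-groupoid. Every Lie $n$-algebroid integrates to a Lie $(n+1)$-groupoid. It integrates to a Lie $n$-groupoid if and only if its monodromy groups are locally uniformly discrete. Symplectic forms integrate to shifted symplectic forms. In particular, every Courant algebroid has a global, finite-dimensional, 2-shifted symplectic integration. We determine when this can be a Lie 2-groupoid, and give an example where it cannot.

## 1. Introduction

Courant algebroids are the symplectic Lie 2-algebroids [Ro]. Jotz Lean [JL] describes this correspondence explicitly, within the larger correspondence between LA-Courant algebroids and Poisson Lie 2-algebroids. These are all infinitesimal objects. Liu, Weinstein and Xu [LWX] asked for the global object that integrates a Courant algebroid. We answer this question by solving the integration problem for all higher Lie algebroids.

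A *Lie ∞-algebroid* $A$ over $M$ is a differential $Q$ on
$$\mathcal O(A)=\Gamma(\operatorname{Sym}(E_1^*\oplus E_2^*\oplus\cdots)),$$
where each $E_p\to M$ has finite rank and $E_p^*$ has degree $p$. It is a *Lie $n$-algebroid* if $E_p=0$ for $p>n$. Put $E_0=TM$. The linear part of $Q$ gives the *tangent complex* $(E,\partial)$, with $E_p$ in cohomological degree $-p$. We make no assumption on the rank of $\partial$.

A *Lie ∞-groupoid* is a simplicial finite-dimensional manifold $G$ whose horn maps $\lambda_j:G_k\to G(\Lambda^k_j)$ are surjective submersions. It is a *Lie $n$-groupoid* if they are diffeomorphisms for $k>n$. As for ordinary Lie groupoids, we then allow $G_k$ to be non-Hausdorff for $k\ge n$. We say that $G$ *integrates* $A$ if $\operatorname{Lie}(G)$ is isomorphic to $A$. Here Lie is the differentiation functor of [Se, LRWZ, CdH], recalled in §2.

### Previous results

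- For $n=1$, Crainic and Fernandes [CF] found the exact obstruction to integrability. Tseng and Zhu [TZ] showed that a stacky integration always exists.
- When $M$ is a point, Rogers and Wolfson [RW] proved that a finite-dimensional integration exists, building on Getzler [Ge] and Henriques [He]. Henriques found the obstruction to truncating his infinite-dimensional integration.
- For general $n$ and $M$, Ševera and Širaň [SS] constructed an infinite-dimensional integration. They also constructed finite-dimensional *local* groupoids over coordinate charts, which glue up to coherent homotopy.
- Special classes of Courant algebroids have been integrated, in some cases locally or in infinite dimensions [LS, MT, SZ, CZ, Al].

Cabrera and del Hoyo [CdH] list the finite-dimensional integration of general higher Lie algebroids, and of Courant algebroids in particular, among the open problems of the subject.

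### New results

Let $\Omega(\Delta^k)$ be the Banach dg algebra of $C^1$ forms on the simplex whose differentials are $C^1$. The Sullivan space of $A$ is
$$K_k=\operatorname{Hom}_{\rm dg}(\mathcal O(A),\Omega(\Delta^k)).$$
Write $\tau_k$ for Duskin's truncation.

**Theorem A.** *Every Lie ∞-algebroid $A$ is integrated by a Lie ∞-groupoid $X$ that admits a stalkwise weak equivalence $\psi:X\to K$. Each $X_k$ is Hausdorff and second countable, of dimension $\sum_p\binom kp\operatorname{rk}E_p$.*

*If $A$ is a Lie $n$-algebroid, then $\tau_{n+1}X$ is a Lie $(n+1)$-groupoid integrating $A$, and its horn maps in degree $n+1$ are étale.*

Let $A$ be a Lie $n$-algebroid with $n\ge2$, and let $e\in(E_n)_m$ satisfy $\partial e=0$. Define $\hat e\in K_n$ to have constant base map $m$, top component $e\cdot\mathrm{vol}$ with $\int\mathrm{vol}=1$, and all other components zero. The *monodromy group* at $m$ is
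$$\mathcal M_m=\{e:\ [\hat e]=0\text{ in }\pi_n(K,m)\}.$$
These groups are *locally uniformly discrete* if no sequence of nonzero $e_\nu\in\mathcal M_{m_\nu}$ converges to a point of the zero section of $E_n$.

**Theorem B.** *For a Lie $n$-algebroid $A$ with $n\geq2$, the following are equivalent.*

1. *Some Lie $n$-groupoid integrates $A$.*
2. *The monodromy groups are locally uniformly discrete.*
3. *$\tau_nX$ is a Lie $n$-groupoid and $X\to\tau_nX$ is étale in every degree.*

This extends the Crainic–Fernandes theorem to all $n$.

**Theorem C.** *Let $\omega$ be a $Q$-invariant symplectic form of degree $n\ge1$ on $A$. Then $X_n$ carries a closed, normalized, multiplicative 2-form that is $n$-shifted symplectic and differentiates to $\omega$. It descends to $\tau_{n+1}X$, and to $\tau_nX$ when the conditions of Theorem B hold.*

**Corollary D.**

1. *Every Courant algebroid integrates to a 2-shifted symplectic Lie 3-groupoid whose horn maps in degree 3 are étale.*
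2. *It integrates to a 2-shifted symplectic Lie 2-groupoid if and only if its monodromy groups are locally uniformly discrete. This holds for every transitive Courant algebroid.*
3. *There is a Courant algebroid of rank 3 over $\mathbb R$ that no Lie 2-groupoid integrates.*

Theorems A and B apply to all the Lie 2-algebroids of [JL]. We do not treat the integration of degenerate Poisson brackets.

**Method.** We build $X$ one degree at a time, as one builds a minimal Kan complex (compare [RW]). Homotopy classes relative to the boundary have varying codimension, because the rank of $\partial$ varies. We therefore take transversals to a smaller distribution $N$, which has constant codimension. It is a linearized, coordinate-independent version of the gauge conditions in [Ge, SS].

## 2. Preliminaries

### Simplicial conventions

Submersions of Banach manifolds are assumed split. Totally degenerate simplices are called *constant* and are identified with points of $M$.

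The horn $\Lambda^k_j$ is obtained from the vertex $j$ by filling $\binom kp$ horns of dimension $p$, for $1\le p<k$. So if the horn maps of $Y$ in degrees below $k$ are submersions, then $Y(\Lambda^k_j)$ is a manifold, built by transverse fibre products.

A *homotopy* from a $k$-simplex $x$ to $x'$ is a $(k+1)$-simplex $h$ with $\lambda_{k+1}h=\lambda_{k+1}s_kx$ and $d_{k+1}h=x'$. Thus homotopies always fix the boundary. In a Kan complex this defines an equivalence relation $\sim$ with two standard properties.

- **(H1)** If one face of a simplex is replaced by a homotopic simplex, the new boundary has a filler.
- **(H2)** Two fillers of the same horn have homotopic remaining faces.

For a Kan complex $X$, the truncation $\tau_kX$ is a quotient of $X$. It agrees with $X$ below degree $k$, equals $X_k/{\sim}$ in degree $k$, and has unique horn fillers above degree $k$ (see [He]).

### Differentiation

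Let $(C,Q)$ be a nonnegatively graded commutative dg algebra. Adjoin variables $\theta_0,\dots,\theta_k$ of degree $-1$, and put $\mathfrak d=Q+\sum\partial/\partial\theta_i$. The degree zero cocycles form a commutative algebra $\mathbb D^kC$. The cosimplicial algebra $\mathbb DC$ is the denormalization of $C$. Its normalized part in degree $p$ consists of the elements $\mathfrak d(\theta_0\cdots\theta_pf)$ with $f\in C^p$.

We use the following results of [CdH] about a simplicial manifold $G$.

- **(D1)** There is a Lie ∞-algebroid $\operatorname{Lie}(G)$ over $G_0$ such that dg maps $\mathcal O(\operatorname{Lie}G)\to C$ correspond naturally to cosimplicial algebra maps $C^\infty(G)\to\mathbb DC$. It depends only on the germ of $G$ along $G_0$.
- **(D2)** On normalized cochains, the universal map is a surjection $\mathrm{ve}$ onto $\mathcal O(\operatorname{Lie}G)$. Taking differentials along $G_0$ identifies the tangent complex of $\operatorname{Lie}(G)$ with the normalized complex of $TG|_{G_0}$.
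- **(D3)** Near $m\in G_0$, the $G_l$ have coordinates in which all degeneracies, and all faces except $d_0$, are those of the simplicial vector space $T_mG$.

Non-Hausdorffness causes no difficulty here, since the paracompact retract $G_0\subset G_l$ has a Hausdorff neighbourhood.

### Infinitesimal simplices

Setting $\theta_0=0$ identifies $\mathbb D^k\mathcal O(A)$ locally with $C^\infty(U)\otimes R$, where $R$ is a finite-dimensional local algebra. Let $A_k^{\inf}$ be the corresponding nilpotent thickening of $M$.

A map from $A_k^{\inf}$ to a Banach manifold is given in a chart $V$ by an element of $C^\infty(U,V)\otimes R$. Smooth maps act on such elements by finite Taylor expansions. This is compatible with regular zero sets and transverse fibre products. By (D1), a simplicial map $A^{\inf}\to G$ induces a morphism $A\to\operatorname{Lie}(G)$.

Let $t_i$ be the barycentric coordinates on $\Delta^k$. Put $\theta=\sum t_i\theta_i$ and $\eta=-d\theta$. For $f\in\mathcal O^p(A)$, define
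$$w(f)=\eta^p(f-\theta\,Qf)=\mathfrak d(\theta\eta^pf)\in\Omega^p(\Delta^k)\otimes\mathbb D^k\mathcal O(A).$$
Since $\theta^2=0$, the map $w$ is multiplicative. Also $dw(f)=\eta^{p+1}Qf=w(Qf)$, and $w$ is compatible with simplicial operators.

Expanding gives $\theta\eta^p=\pm\sum_{i_0<\dots<i_p}\varpi_{i_0\dots i_p}\theta_{i_0}\cdots\theta_{i_p}$, where
$$\varpi_{i_0\dots i_p}=p!\sum_j(-1)^jt_{i_j}\,dt_{i_0}\cdots\widehat{dt_{i_j}}\cdots dt_{i_p}$$
are the Whitney forms. In particular $\mathrm{vol}=\varpi_{0\dots k}$. So **$w$ takes values in Whitney forms**, and
$$\int_{\Delta^p}w(f)=\pm\mathfrak d(\theta_0\cdots\theta_pf).\tag{1}$$
We fix signs by identifying this normalized element with $f$.

## 3. The Sullivan space

A complex of Banach spaces is *contractible* if it has a bounded contraction. Its tensor product with any $E_m$ is then contractible as well.

For a subcomplex $L\subset\Delta^k$, let $\Omega(L)$ be the compatible families of forms on its faces. Let $\Omega(L,L')$ be those that vanish on $L'$. Put
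$$\mathcal N_k=\Big\{\alpha\in\Omega(\Delta^k,\partial\Delta^k):\int_{\Delta^k}\alpha=0\Big\}.$$

**Lemma 1.**

(a) *The restriction $\Omega(\Delta^k)\to\Omega(L)$ has a bounded linear section $\mathrm{ext}$.*

(b) *If $L'\subset L$ are cones with the same apex, then $\Omega(L,L')$ is contractible.*

(c) *$\mathcal N_k$ is contractible.*

*Proof.* (a) Let $\alpha$ be a form on a face $\sigma$ that vanishes on $\partial\sigma$. Extend it by $\chi(\sum_{i\in\sigma}t_i)\,\pi_\sigma^*\alpha$. Here $\pi_\sigma$ is the radial projection onto $\sigma$, and $\chi$ is smooth, zero near $0$, with $\chi(1)=1$. The extension vanishes on every face not containing $\sigma$. Apply this to the faces of $L$ in order of increasing dimension.

(b) Use the radial homotopy operator at the apex.

(c) We have $\mathcal N_0=0$. For $k\geq1$, let $\Omega'\subset\Omega(\Delta^k,\Lambda^k_k)$ consist of the forms whose integrals over $\Delta^k$ and over the last face vanish. Stokes' theorem and (a) give degreewise split exact sequences of complexes
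$$0\to\Omega'\to\Omega(\Delta^k,\Lambda^k_k)\to(\mathbb R\xrightarrow{\ \cong\ }\mathbb R)\to0,\qquad 0\to\mathcal N_k\to\Omega'\to\mathcal N_{k-1}\to0.$$
If two terms of such a sequence are contractible, so is the third. The claim follows by induction. ∎

### Charts

A graded algebra map $\varphi:\mathcal O(A)\to\Omega(\Delta^k)$ consists of a $C^2$ map $f:\Delta^k\to M$ and $p$-forms with values in $f^*E_p$, for $1\le p\le k$. These maps form a metrizable, second countable Banach manifold.

To get a chart, approximate $f$ by a smooth map. Along that map, use an exponential map and parallel transport to choose coordinates on $A$ depending smoothly on $t\in\Delta^k$. Near a constant $\varphi$ we use coordinates independent of $t$.

In a chart, $\varphi$ becomes an element $a\in(\Omega(\Delta^k)\otimes W)^0$, where $W$ is the graded fibre of $E$. The equation defining $K_k$ is
$$F(a):=da-q(a)=0.$$
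Here $q$ is polynomial in the $dt_i$ and the positive-degree components of $a$, with coefficients smooth in $t$ and the degree zero component. Put $D_a=d-q'(a)$. The identity $Q^2=0$ gives the Bianchi identity $D_aF(a)=0$.

For $\varphi\in K_k$, let $\mathcal E_\varphi$ be the complex of derivations along $\varphi$, with differential $D_\varphi v=dv-(-1)^{|v|}vQ$. In a chart it is $(\Omega(\Delta^k)\otimes W,D_a)$. Each degree involves only finitely many $E_p$.

Fix connections on the $E_p$. They identify $\mathcal E_\varphi$ with the forms on $\Delta^k$ with values in $f^*E$.

**Lemma 2.** *For each vertex $j$ there is an isomorphism of dg $\Omega(\Delta^k)$-modules*
$$g_\varphi:\Omega(\Delta^k)\otimes E_{f(j)}\to\mathcal E_\varphi.$$
*It depends smoothly on $\varphi$, commutes with restriction to faces containing $j$, and is the identity for constant $\varphi$.*

*Proof.* Trivialize $f^*E$ and write $D_\varphi=d-\Gamma$. Pull back along the radial contraction $\Delta^k\times[0,1]\to\Delta^k$ at $j$. The result has the form
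$$(d-\Gamma_s)+ds\,(\partial_s-\beta_s),$$
where $\Gamma_1=\Gamma$ and $d-\Gamma_0$ is the differential of $\Omega(\Delta^k)\otimes E_{f(j)}$. This operator squares to zero, so $\partial_s-\beta_s$ commutes with $d-\Gamma_s$.

Solve $\partial_sg_s=\beta_sg_s$ with $g_0=1$. Then $g=g_1$ is invertible and satisfies $dg=\Gamma g-g\Gamma_0$. The Dyson series shows that $g$ is $C^1$ and depends smoothly on $\Gamma$. The formula for $dg$ shows the same for $dg$. As a parallel transport, $g$ is independent of the trivialization and has the remaining properties. ∎

From now on use the vertex $0$, unless another is specified. Define
$$Iv=\int_{\Delta^k}g_\varphi^{-1}v,\qquad N_\varphi=g_\varphi Z^0(\mathcal N_k\otimes E_{f(0)}).$$
Thus $N_\varphi$ consists of the degree zero cocycles $v$ that vanish on $\partial\Delta^k$ and have $Iv=0$.

Fix a contraction $H$ of $\mathcal N_k$. The Whitney forms span a finite-dimensional space meeting $\mathcal N_k$ trivially. So there is a bounded graded projection $\mathrm{pr}:\Omega(\Delta^k)\to\mathcal N_k$ that kills them. Then
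$$\Pi_\varphi=D_\varphi\,g_\varphi\,H\,\mathrm{pr}\,g_\varphi^{-1}\tag{2}$$
is a smooth family of projections of $\mathcal E^0_\varphi$ onto $N_\varphi$.

Part (a) of the next result is due to Ševera and Širaň [SS] for Lie $n$-algebroids. We give a proof that also covers $n=\infty$.

**Proposition 3.**

(a) *Each $K_k$ is a Banach manifold with $T_\varphi K_k=Z^0\mathcal E_\varphi$. All horn maps of $K$ are surjective submersions.*

(b) *$N$ is a split subbundle of $TK_k$. For $z\in K_{k+1}$ and any $j$, there is a bounded linear map $N_{d_jz}\to\ker T_z\lambda_j$ whose composite with $Td_j$ is the identity.*

(c) *$w$ defines a simplicial map $A^{\inf}\to K$.*

*Proof.* *Manifolds and submersions.* Let $L$ be a vertex or a horn. By Lemmas 1 and 2, the subcomplex $\mathcal I\subset\mathcal E_\varphi$ of elements vanishing on $L$ has a contraction $H'$. In a chart at $\varphi$, define
$$\Phi(a)=\Big(a|_L,\ D_\varphi H'\big(F(a)-\mathrm{ext}(F(a)|_L)\big)\Big)\in(\Omega(L)\otimes W)^0\times Z^1\mathcal I.$$
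On $\mathcal I^0$ its derivative at $\varphi$ is $(0,D_\varphi)$, and $H'$ is a right inverse of $D_\varphi:\mathcal I^0\to Z^1\mathcal I$. So $\Phi$ is a submersion near $\varphi$.

Suppose that $F(a)|_L=0$ and that the second component of $\Phi(a)$ vanishes. The Bianchi identity gives
$$F(a)=H'(D_\varphi-D_a)F(a).$$
For $a$ near $\varphi$ this forces $F(a)=0$. Hence locally $K_k=\Phi^{-1}(K(L)\times0)$.

When $L$ is a vertex, this exhibits $K_k$ as the regular zero set of $D_\varphi H'F$, with tangent space $Z^0\mathcal E_\varphi$. Since $F(w)=0$, it also proves (c). When $L$ is a horn, $K(L)$ is a manifold by induction. The horn map is then locally a base change of $\Phi$, hence a submersion.

*Surjectivity.* Let $\Lambda=\Lambda^k_j$. Consider finite sums $\beta=\sum\alpha_i\otimes Z_i$ of total degree $-1$. Here $\alpha_i\in\Omega(\Delta^k,\{j\})$, and $Z_i$ is contraction with a compactly supported section of some $E_p$ with $p\geq1$. The formula
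$$V_\beta(\varphi)=D_\varphi\Big(\sum\alpha_i\cdot\varphi Z_i\Big)=\sum\big(d\alpha_i\cdot\varphi Z_i\pm\alpha_i\cdot\varphi[Q,Z_i]\big)$$
defines smooth vector fields on $K_k$ and $K(\Lambda)$, related by $\lambda_j$.

These vector fields are complete. Indeed, the base map moves pointwise along compactly supported vector fields on $M$. Each higher component then satisfies an inhomogeneous linear ODE whose coefficients depend on the lower components. So the image of $\lambda_j$ is invariant under their flows.

The flows preserve the fibre $K(\Lambda)_m$ of evaluation at $j$. By Lemmas 1 and 2, its tangent space at $a$ is
$$Z^0\mathcal E_a(\Lambda,\{j\})=D_a\mathcal E_a^{-1}(\Lambda,\{j\}).$$
The vectors $V_\beta(a)$ fill this space, even with a fixed finite family of $Z_i$. By the open mapping theorem for $C^1$ maps, applied to the time-one flow as a function of the $\alpha_i$, the orbits are open in $K(\Lambda)_m$. Radial scaling connects every point of this fibre to the constant horn. So the fibre is a single orbit, and it lies in the image of $\lambda_j$.

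(b) The first claim follows from (2). For $\nu\in N_{d_jz}$, the element $gHg^{-1}\nu$ is a primitive of $\nu$ vanishing on the boundary. Extend it by zero on the horn, then to $\Delta^{k+1}$ by Lemma 1(a), and apply $D_z$. ∎

## 4. Slices

Let $Y$ be a truncated semi-simplicial Banach manifold, so that only face maps are given. Suppose that $Y_0=M$, and that $\psi:Y\to K$ is smooth, commutes with faces, and is the identity in degree zero. Put $P_0=M$ and
$$P_k=K_k\times_{K(\partial\Delta^k)}Y(\partial\Delta^k).$$
A point of $P_k$ is a simplex of $K$ with a lift of its boundary to $Y$. Two points are *homotopic* if they have the same lifted boundary and their simplices are homotopic. We regard $\nu\in N$ as the tangent vector $(\nu,0)$.

When $P_k$ is a manifold, call a smooth map $S\to P_k$ *transverse* if $TS\to TP_k/N$ has a bounded right inverse at every point. Call it a *slice* if $TS\to TP_k/N$ is an isomorphism at every point.

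The space $Y(\partial\Delta^k)$ is usually singular. The key fact is that $P_k$ is nevertheless smooth.

**Lemma 4.** *Let $k\ge1$, and suppose that $Y_l\to P_l$ is transverse for all $l<k$.*

(a) *$P_k$ is a Banach manifold, built by transverse fibre products. Each $\lambda_j:P_k\to Y(\Lambda^k_j)$ is a submersion.*

(b) *If $Y_{k-1}\to P_{k-1}$ is a slice, then $I$ induces an isomorphism $(\ker T\lambda_k)/N\cong E_k$ at every point of $P_k$.*

(c) *If $S\to P_k$ is transverse, then each $S\to Y(\Lambda^k_j)$ is a submersion.*

(d) *Let $S\to P_k$ be transverse, and let $y_0\in S$ have image $p_0$. For $p$ near $p_0$ there are $y(p)\in S$ and a homotopy $h(p)$ from the image of $y(p)$ to $p$. Both are smooth in $p$, with $y(p_0)=y_0$ and $h(p_0)$ the trivial homotopy.*

*Proof.* (a) By Proposition 3,
$$B=Y(\Lambda^k_j)\times_{K(\Lambda^k_j)}K_k$$
is a manifold submersing onto $Y(\Lambda^k_j)$. Taking the missing face gives a smooth map $B\to P_{k-1}$, and $P_k=B\times_{P_{k-1}}Y_{k-1}$.

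Let $V$ be the vertical tangent space of $B\to Y(\Lambda^k_j)$. Proposition 3(b) lifts $N\subset TP_{k-1}$ to $V$. Transversality lifts $TP_{k-1}/N$ to $TY_{k-1}$. Hence $V\oplus TY_{k-1}\to TP_{k-1}$ has a bounded right inverse. Since only vertical vectors of $B$ were used, this proves both claims.

(b) Trivialize by $g$. This is compatible with the last face, which contains the vertex $0$. An element of $\ker T\lambda_k$ is a pair $(v,\xi)$, where $v$ is a cocycle vanishing on $\Lambda^k_k$ and $\xi\in TY_{k-1}$ has image $(d_kv,0)$ in $TP_{k-1}$. Stokes' theorem gives $I(d_kv)=\pm\partial Iv$.

If $Iv=0$, then $d_kv\in N$. The slice condition gives $\xi=0$. So $d_kv=0$ and $v\in N$.

Given $e\in E_k$, the cocycle $v_0=D(\varpi_{0\dots k-1}\otimes e)$ vanishes on $\Lambda^k_k$ and has $Iv_0=\pm e$. Write $(d_kv_0,0)$ as the image of some $\xi\in TY_{k-1}$ plus $D\mu$, with $\mu\in\mathcal N_{k-1}\otimes E$. Extend $\mu$ to $\tilde\mu\in\Omega'\otimes E$, with $\Omega'$ as in Lemma 1. Then $(v_0-D\tilde\mu,\xi)$ lies in $\ker T\lambda_k$ and has integral $\pm e$.

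(c) This follows from (a), because $T\lambda_j$ kills $N$.

(d) The pairs $(y,h)$, with $h$ a homotopy starting at the image of $y$, form the manifold $S\times_{K(\Lambda^{k+1}_{k+1})}K_{k+1}$. Map it to $P_k$ by the endpoint of $h$. The trivial homotopies contribute the image of $TS$ to the derivative. The vertical vectors contribute $N$, by Proposition 3(b). So the map is a submersion at the trivial homotopy of $y_0$. Take a local section. ∎

## 5. Proof of Theorem A

We construct $X_k$ inductively, starting from $X_0=M$, with the following properties.

1. $X_k$ is Hausdorff and second countable, and $X_k\to P_k$ is a slice.
2. $X_{\le k}$ is a truncated simplicial manifold, and $\psi$ is simplicial.
3. In degrees at most $k$, the map $w$ lifts to a simplicial map $\iota:A^{\inf}\to X$.
4. $P_k$ is covered by open sets whose inclusions are smoothly homotopic to maps factoring through $X_k$.

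Suppose this has been done below degree $k$. By Lemma 4, $P_k$ is a Hausdorff, second countable Banach manifold. The subbundle $N$ has the constant finite codimension
$$\dim X(\Lambda^k_k)+\operatorname{rk}E_k=\sum_p\binom kp\operatorname{rk}E_p.$$

The simplicial identities define degeneracies $s_i:X_{k-1}\to P_k$, making $(X_0,\dots,X_{k-1},P_k)$ a truncated simplicial object. The map $w$, together with the lifts of its faces, defines $\iota:A_k^{\inf}\to P_k$. This map is compatible with faces and degeneracies.

The degenerate locus $\Sigma=\bigcup_is_iX_{k-1}$ is closed in $P_k$. We first construct a slice that contains $\Sigma$ and through which $\iota$ factors.

### Step 1: local equations

Let $p\in\Sigma$ lie over $\varphi\in K_k$. For $p'$ near $p$, put $f_p(p')=\Pi_\varphi(a)\in N_p$, where $a$ is the coordinate of the simplex of $p'$ in a chart at $\varphi$. The derivative of $f_p$ at $p$ is the identity on $N_p$.

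If $p\in M$, then $f_p\circ\iota=0$, because $w$ takes values in Whitney forms. If $p\notin M$, shrink the domain so that it misses $M$.

Put $r_i=s_id_i$ and $J=\{i:r_ip=p\}$. For each $i\in J$, in decreasing order, replace $f_p$ by $f_p-f_p\circ r_i$ near $p$. This makes $f_p$ vanish on the image of $s_i$. It preserves vanishing on the image of $s_j$ for $j>i$, since $r_is_j=s_js_id_i$.

These replacements do not change the derivative along $N$, because $Tr_i$ kills $N$. They preserve $f_p\circ\iota=0$, because $\iota$ is simplicial.

Choose a neighbourhood $U_p$ of $p$ that misses the images of the $s_i$ with $i\notin J$, and on which $Tf_p|_N$ is invertible. Then
$$\sigma_p=(Tf_p|_N)^{-1}f_p$$
is a section of $N$ over $U_p$. It vanishes on $\Sigma$ and on $\iota$. At points of $\Sigma$, its derivative along $N$ is the identity.

### Step 2: gluing

The manifold $P_k$ need not have smooth partitions of unity. We pull them back along the boundary map $b:P_k\to X_{k-1}^{k+1}$.

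Each $b\circ s_i$ is a closed embedding. Degenerate simplices with the same boundary are equal, by the simplicial identities. So $b|_\Sigma$ is a topological embedding. Choose open sets $O_p\ni b(p)$ with $\Sigma\cap b^{-1}(O_p)\subset U_p$. Choose a locally finite smooth partition of unity $\chi_\alpha$ on $O=\bigcup O_p$ with $\operatorname{supp}\chi_\alpha\subset O_{p(\alpha)}$.

The set
$$U=\{p\in b^{-1}(O):\ p\in U_{p(\alpha)}\text{ whenever }b(p)\in\operatorname{supp}\chi_\alpha\}$$
is an open neighbourhood of $\Sigma$. On $U$, put $\sigma=\sum(\chi_\alpha\circ b)\,\sigma_{p(\alpha)}$. This section vanishes on $\Sigma$ and on $\iota$, and its derivative along $N$ is the identity on $\Sigma$.

Let $X_k^\circ$ be the set of zeros of $\sigma$ at which the derivative along $N$ is invertible. It is a regular zero set whose tangent spaces are complementary to $N$. It contains $\Sigma$, and $\iota$ factors through it.

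### Step 3: the remaining homotopy classes

Through each $p\in P_k$ choose a small disc that is a slice. Lemma 4(d) gives a neighbourhood of $p$ that is smoothly homotopic into this disc. Countably many of these neighbourhoods cover $P_k$. Let $X_k$ be the disjoint union of $X_k^\circ$ and the corresponding discs. Properties 1–4 hold, which completes the induction.

### The Kan condition and the weak equivalence

The horn maps of $X$ are submersions by Lemma 4(c). To fill a horn in $X$, first fill its image in $K$. The missing face is a point of $P_{k-1}$, so by property 4 it is homotopic to the image of a point of $X_{k-1}$. By (H1), the horn extends to a point of $P_k$. By property 4 again, some point of $X_k$ has the same boundary.

So $X$ is a Lie ∞-groupoid. Property 4, applied to germs of smooth families, is the standard relative homotopy lifting criterion for $\psi$ to be a stalkwise weak equivalence.

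### The Lie algebroid of $X$

By (D1), $\iota$ gives a $C^\infty(M)$-linear dg map $\iota^*:\mathcal O(\operatorname{Lie}X)\to\mathcal O(A)$. For $f\in\mathcal O^p(A)$, consider the normalized cochain
$$c_f(x)=\int_{\Delta^p}\psi(x)(f).$$
Since $\psi\iota=w$, equation (1) gives $\iota^*(\mathrm{ve}\,c_f)=f$. Hence $\iota^*$ is surjective.

The horn maps in degree $p$ have fibres of dimension $\operatorname{rk}E_p$. By (D2), the source and target of $\iota^*$ are, in each degree, the sections of vector bundles of equal rank. So $\iota^*$ is an isomorphism.

### Truncation

Now let $A$ be a Lie $n$-algebroid. The horn maps of $X$ are then étale above degree $n$.

**Lemma 5.** *Let $k\ge n$, and suppose that $X_k\to X_k/{\sim}$ is locally injective. Then $\tau_kX$ is a Lie $k$-groupoid integrating $A$, and $X\to\tau_kX$ is étale in every degree.*

*Proof.* The homotopies between $k$-simplices form a manifold. Its two endpoint maps to $X_k$ are base changes of horn maps in degree $k+1$, so they are étale. Thus whenever $x\sim x'$, there is a local diffeomorphism taking $x$ to $x'$ and preserving homotopy classes. The open sets on which the projection is injective therefore give a smooth atlas on $X_k/{\sim}$.

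For $l>k$, inductively give $(\tau_kX)_l$ the smooth structure of $(\tau_kX)(\Lambda^l_j)$. For each $j$, this makes the surjection $X_l\to(\tau_kX)_l$ étale. So the structure is independent of $j$, all structure maps are smooth, and the horn maps are submersions. Finally, $X$ and $\tau_kX$ have the same germ along $M$. ∎

For $k=n+1$ the hypothesis holds automatically, because a horn map on $X_{n+1}$ is étale and constant on homotopy classes. This proves Theorem A. ∎

## 6. Proof of Theorem B

The implication (3)⇒(1) is clear.

### 6.1 Discreteness is sufficient

Call an $n$-simplex a *sphere* if its boundary is constant.

**Lemma 6.** *Let $z_\nu\in X_n$ be nonconstant spheres converging to a constant simplex $m$. For large $\nu$ we have $\psi z_\nu\sim\hat e_\nu$, where $e_\nu\ne0$ and $e_\nu\to0_m$.*

*Proof.* Use a chart centred at $m$. Near $m$, the equation $\Pi_m(a)=0$ defines a slice $S\subset P_n$. We first show that every sphere $a\in S$ close to $m$ has the form $\hat e$.

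Write $a=a'+b$, with $a'=m'+e\cdot\mathrm{vol}$ and $b\in(\mathcal N_n\otimes W)^0$. We have $F(a)=0$. Also $F(a')=\pm(\partial_{m'}e)\,\mathrm{vol}$, so $\mathrm{pr}\,F(a')=0$. As $a\to m$, it follows that
$$0=\mathrm{pr}\,(F(a)-F(a'))=D_mb+o(\|b\|).$$
The slice equation says $D_mHb=0$. Hence $b=HD_mb=o(\|b\|)$, and so $b=0$. Then $\partial_{m'}e=0$ and $a=\hat e$.

Lemma 4(d) now gives homotopies $h_\nu\to m$ from $\hat e_\nu$ to $\psi z_\nu$, with $e_\nu\to0_m$.

Suppose that $e_\nu=0$. Then $h_\nu$ defines a point of $P_{n+1}$ near $m$, with last face $z_\nu$ and all other faces constant. It lies in the same fibre of $\lambda_{n+1}$ as a constant simplex. In a submersion chart at $m$, these fibres are connected. Since $E_{n+1}=0$, Lemma 4(b) shows that their tangent spaces equal $N$. So $d_{n+1}:P_{n+1}\to X_n$ is constant on them. This makes $z_\nu$ constant, a contradiction. ∎

Assume (2). By Lemma 5, it suffices to show that $X_n\to X_n/{\sim}$ is locally injective. If it is not, there are homotopic pairs $x_\nu\ne x'_\nu$ with a common limit $x$.

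Take the $\Lambda^{n+1}_{n+1}$-horn of $s_0x_\nu$ and replace its face $d_1$ by $x'_\nu$. The new horn has a filler $y_\nu$, with $y_\nu\to s_0x$. By (H1) and (H2),
$$d_{n+1}y_\nu\sim s_0d_nx_\nu,$$
and both sides converge to $s_0d_nx$.

The two sides are distinct for large $\nu$. Otherwise $y_\nu$ and $s_0x_\nu$ would have the same $\Lambda^{n+1}_1$-horn. They would then be equal, since $\lambda_1$ is étale, and this would give $x'_\nu=x_\nu$.

Apply this construction $n$ times. The operator $(s_0d_n)^n$ sends each simplex to the constant simplex at its first vertex. We obtain nonconstant null-homotopic spheres converging to a constant. By Lemma 6, this contradicts (2). So (2) implies (3).

### 6.2 Discreteness is necessary

Let $G$ be any Lie $n$-groupoid integrating $A$. We show that $\pi_n(G,m)$ is a Lie group whose exponential map kills $\mathcal M_m$. The proof subdivides a null-homotopy in $K$ and transfers the small pieces to $G$.

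**Step 1: the exponential map.** Put
$$\mathcal H_l=\{y\in G_{n-1+l}:\ d_iy\text{ is constant for all }i>l\},$$
with faces and degeneracies indexed by $0,\dots,l$. The space $\mathcal H_0$ is a manifold, being the preimage of $M$ under a horn map. The horn maps of $\mathcal H$ in degree $l$ are base changes of those of $G$ in degree $n-1+l$. So $\mathcal H$ is the nerve of a Lie groupoid.

Along $M$, its Lie algebroid has fibre $E_n$ and anchor $\partial$. Its isotropy group at $m$ is the set of spheres at $m$. This is $\pi_n(G,m)$, because homotopic $n$-simplices of $G$ are equal.

Thus each $e\in(E_n)_m$ with $\partial e=0$ generates a one-parameter subgroup $\gamma_e$ of $\pi_n(G,m)$. It is an integral curve of $\sum e^iV_i$, where the $V_i$ are the invariant vector fields of a local frame. In coordinates, locally uniformly in $m$,
$$\gamma_e(1)=m+e+O(|e|^2).$$
So $\gamma_e(1)\neq m$ for all nonzero such $e$ in a neighbourhood of the zero section. It remains to prove that
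$$e\in\mathcal M_m\ \Longrightarrow\ \gamma_e(1)=m.\tag{3}$$

**Step 2: a space mapping to both $G$ and $K$.** Let $\operatorname{Pair}(\Delta^k)$ be the simplicial manifold with $l$-simplices $(\Delta^k)^{l+1}$. Let $C(\Delta^k)$ be its complex of normalized cochains of class $C^{n+3}$. For $k\le n+1$, let $Y_k$ be a small neighbourhood of the constant maps in the space of $C^{n+3}$ simplicial maps
$$u:\operatorname{Pair}(\Delta^k)\to G.$$
Only finitely many degrees matter, since $G$ is $(n+1)$-coskeletal.

Let $v_0,\dots,v_k$ be the vertices of $\Delta^k$. Giving $u$ is equivalent to giving the maps
$$U_l(x_1,\dots,x_l)=u(v_0,x_1,\dots,x_l),$$
subject only to compatibility with the degeneracies and with the faces other than $d_0$. The inverse construction is $u(x_0,\dots,x_l)=d_0U_{l+1}(x_0,\dots,x_l)$. In the coordinates (D3), these conditions are linear. Hence $Y_k$ is a Banach manifold. By the Dold–Kan correspondence,
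$$T_mY_k=Z^0(C(\Delta^k)\otimes E_m).$$

Evaluation on $(v_0,\dots,v_k)$ defines a map $Y\to G$. Differentiation defines a smooth map $\psi:Y\to K$, by
$$\psi(u)(\mathrm{ve}\,c)=\mathrm{ve}(u^*c).$$
On the right, $\mathrm{ve}:C(\Delta^k)\to\Omega(\Delta^k)$ is the classical van Est map. In degree $l$ it is a differential operator of order $l$, and it is left inverse to integration over affine simplices. For smooth $u$, the formula defines a dg map by (D1). For general $u$ it does so because smooth maps are dense in our charts. At a constant map, $T\psi=\mathrm{ve}\otimes1$.

**Step 3: $Y_k\to P_k$ is transverse near the constants.** The proof of Lemma 1 applies to $C$, with $\int\circ\,\mathrm{ve}$ as the integral. For extensions, apply the cutoff and projection in each variable. For the cone contraction, insert the apex as the first argument. Integrating Whitney forms supplies cochains with prescribed integrals.

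Put $\mathcal P=C(\partial\Delta^k)\times_{\Omega(\partial\Delta^k)}\Omega(\Delta^k)$. The map $C(\Delta^k)\to\mathcal P/\mathcal N_k$ is degreewise split surjective. Its kernel is the analogue of $\mathcal N_k$ for $C$, so it is contractible. The map therefore has a bounded section that is a chain map.

Assume transversality below degree $k$. By Lemma 4(a), $T_mP_k=Z^0(\mathcal P\otimes E_m)$. Since $\mathcal N_k$ is contractible,
$$T_mP_k/N=Z^0((\mathcal P/\mathcal N_k)\otimes E_m).$$
The section above gives transversality at $m$. Transversality is an open condition, so we shrink $Y_k$ and continue inductively.

**Step 4: transferring a null-homotopy.** Let $e\in\mathcal M_m$. Choose $\varphi\in K_{n+1}$ with $d_0\varphi=\hat e$ and all other faces constant.

The simplices of $G$ whose $(n-1)$-skeleton is constant at $m$ form the Eilenberg–Mac Lane complex of $\pi_n(G,m)$. So the cocycle
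$$(x_0,\dots,x_n)\mapsto\gamma_e\Big(\int_{[x_0,\dots,x_n]}\mathrm{vol}\Big)$$
defines a smooth simplicial map $u_e:\operatorname{Pair}(\Delta^n)\to G$. It is constant on each proper face of $\Delta^n$, and it differentiates to $\hat e$.

Let $L$ be a fine subdivision of $\Delta^{n+1}$, with ordered vertices. Restricting $\varphi$ gives a map $\varphi_L:L\to K$. Restricting $u_e$, and using constant maps on the other faces, lifts $\varphi_L|_{\partial L}$ to $u:\partial L\to Y$.

Fix metrics on the $K_l$ and $Y_l$. The *size* of a simplex is its distance from the constant simplex at its first vertex. The sizes of all simplices of $\varphi_L$ and $u$ tend uniformly to zero with the mesh of $L$.

We claim that $u$ extends to $L$ when the mesh is small enough. We construct the extension skeleton by skeleton, together with a simplicial homotopy $L\times\Delta^1\to K$ from $\psi u$ to $\varphi_L$. This homotopy is constant on $\partial L$ and on vertices. For a $k$-simplex $\sigma\notin\partial L$ with $k\geq1$, do the following.

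1. Fill the $k+1$ simplices of the prism $\sigma\times\Delta^1$ in turn, starting from the end given by $\varphi_L$. Call the last one $z$. Its free face $d_{k+1}z$ has boundary lifted to $Y$, and so defines a point $p\in P_k$.
2. Apply Lemma 4(d) at a constant simplex to get $y(p)$ and $h(p)$. Put $u(\sigma)=y(p)$.
3. Take the $\Lambda^{k+2}_k$-horn of $s_kz$, replace its last face by $h(p)$, and fill it. Replace $z$ by the face $d_k$ of this filler. The new $z$ has the same horn as before, and its free face is $\psi u(\sigma)$.

Each operation applies a local section of a submersion. Near the constant data at a given point of $M$, the operations can be chosen continuously, sending those data to the constant solution. All vertices lie in the compact image of the base map of $\varphi$. Hence for every $\epsilon>0$ there is $\delta>0$, independent of $L$ and $\sigma$, such that data of size less than $\delta$ have a solution of size less than $\epsilon$. There are only $n+1$ skeleta to treat, so the claim follows.

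Now compose with $Y\to G$. The resulting map $\partial L\to G$ extends over the ball $L$, so it is null-homotopic. It is constant on the $(n-1)$-skeleton. By the homotopy addition theorem, its class in $\pi_n(G,m)$ is the oriented sum of its $n$-simplices. That sum is $\gamma_e(1)$, because the volumes add up to $1$. This proves (3), and with it Theorem B. ∎

## 7. Proof of Theorem C

We use the transgression of $\omega$, as in [SS]. For $v,v'\in T_\varphi K_k$, evaluating $\omega$ gives a form $\omega_\varphi(v,v')\in\Omega^n(\Delta^k)$. It is closed, since $L_Q\omega=0$ and $v,v'$ are cocycles. Define 2-forms on $K_n$ and $X_n$ by
$$\omega_K(v,v')=\int_{\Delta^n}\omega_\varphi(v,v'),\qquad\omega_X=\psi^*\omega_K.$$

Transgression commutes with the de Rham differential, so $d\omega_X=0$. An $n$-form pulled back from $\Delta^{n-1}$ vanishes, so $s_i^*\omega_X=0$. Stokes' theorem on $\Delta^{n+1}$ gives $\sum(-1)^id_i^*\omega_X=0$.

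**Nondegeneracy.** Let $v$ and $v'$ lie in the normalized tangent complex of $X$ at $m$, in degrees $p$ and $n-p$. Their pairing is the signed sum, over $(p,n-p)$-shuffles, of $\omega_X$ evaluated on the corresponding degeneracies of $v$ and $v'$. By definition [CZ], $\omega_X$ is $n$-shifted symplectic if this pairing is perfect on homology.

The shuffles triangulate $\Delta^p\times\Delta^{n-p}$. So the pairing equals
$$\pm\int_{\Delta^p\times\Delta^{n-p}}\omega_m(v,v')=\pm\,\omega_m(Iv,Iv').$$
By Lemma 4(b), $I$ identifies the normalized tangent complex with $E_m$. Hence the pairing is already perfect on chains.

**Differentiation.** Regard $\omega_X$ as a cochain on $TX\oplus TX$, and $\omega$ as a function on $TA\oplus TA$. There is a tautological dg map
$$\mathcal O(A)\to\mathcal O(TA\oplus TA)[\epsilon_1,\epsilon_2]/(\epsilon_1,\epsilon_2)^2.$$
Applying $\mathbb D$ and composing with $\iota$ gives the tangent map $(TA\oplus TA)^{\inf}\to TX\oplus TX$. Since $\psi\iota=w$, and $w$ is natural and multiplicative, this map pulls $\omega_X$ back to $\int_{\Delta^n}w(\omega)$. By (1), this is $\omega$.

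**Descent.** On the manifold of homotopies between $n$-simplices, all faces except the two endpoints are degenerate. Normalization and multiplicativity show that the two endpoint pullbacks of $\omega_X$ agree. So $\omega_X$ descends along the étale quotients of Lemma 5, with all its properties. ∎

## 8. Proof of Corollary D

A Courant algebroid $\mathsf E\to M$ with anchor $\rho$ corresponds to a symplectic Lie 2-algebroid [Ro], with tangent complex
$$T^*M\xrightarrow{\rho^*}\mathsf E\xrightarrow{\rho}TM.$$
Theorems A, B and C give part 1 and the criterion in part 2. If $\rho$ is surjective, then $\mathcal M_m\subset\ker\rho_m^*=0$, so the criterion holds.

For part 3, let $\mathsf E=\mathbb R\times\mathbb R^3\to\mathbb R$. Give it the zero anchor, the Euclidean pairing, and the bracket
$$[u,v](x)=c(x)\,u(x)\times v(x),\qquad c(x)=1+x^2.$$
This is a bundle of quadratic Lie algebras, hence a Courant algebroid. Its Lie 2-algebroid has coordinates $x,\xi^i,p$ of degrees $0,1,2$. With a suitable sign for $p$,
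$$Qx=0,\qquad Q\xi^1=-c\,\xi^2\xi^3\ \text{ and cyclically},\qquad Qp=c'\,\xi^1\xi^2\xi^3.$$

Let $\vartheta^i$ be a basis of left-invariant forms on $SU(2)$ with $d\vartheta^1=-\vartheta^2\vartheta^3$ and cyclically. Put $V=\int_{SU(2)}\vartheta^1\vartheta^2\vartheta^3\neq0$. Choose a smooth map $f:\Delta^3\to SU(2)$ that is constant near the boundary and has degree one.

Fix $x$, and set $\xi^i=c(x)^{-1}f^*\vartheta^i$. The form $\beta=c'(x)\,\xi^1\xi^2\xi^3$ has integral
$$e(x)=\frac{2Vx}{(1+x^2)^3}.$$
By Lemma 1(c), $\beta-e(x)\,d\varpi_{123}=d\mu$ for some $\mu\in\mathcal N_3$. Set $p=e(x)\varpi_{123}+\mu$.

These forms define a 3-simplex of $K$ whose zeroth face is $\widehat{e(x)}$ and whose other faces are constant. Thus $e(x)\in\mathcal M_x$. These elements are nonzero for $x\neq0$ and tend to zero as $x\to0$. By Theorem B, no Lie 2-groupoid integrates $\mathsf E$. ∎
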